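\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title{Shock formation for small solutions\\ of quasilinear hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
We prove that solutions of the Cauchy problem in $\R^{1+d}$, $d=2,3$,
\begin{equation}\label{cauchy}
A^0(U)\pa_tU+\sum_{j=1}^dA^j(U)\pa_jU=0,\qquad\qquad U\big|_{t=0}=\ve U_0,
\end{equation}
form shocks, however small $\ve>0$ is, when the fastest waves violate the null condition. Here $A^0,\dots,A^d$ are smooth real symmetric $n\times n$ matrices defined near $U=0$, with $A^0$ positive definite and normalized by $A^0(0)=1$, and $U_0\in C_0^\infty$. Neither the system nor the data need be rotationally symmetric. The class contains the equations of nonlinear elasticity, of compressible fluids and of magnetohydrodynamics, as well as wave equations whose metric depends on the first derivatives of the solution.

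The result is predicted by H\"ormander's asymptotic equation \cite{H}. Lindblad \cite{L} proved global existence for $g^{\alpha\beta}(\phi)\pa_\alpha\pa_\beta\phi=0$, a case where the asymptotic equation has global solutions, and the weak null condition of \cite{LR} asks how far this goes. Our concern is the other half of the prediction: if the asymptotic equation breaks down, then so should the solution, at the same time and in the same way.

To write down the asymptotic equation for \eqref{cauchy}, put $A(U,\xi)=\sum\xi_jA^j(U)$. Let $\lambda(U,\xi)$ be the largest root of $\det(A(U,\xi)-\lambda A^0(U))=0$, and let $\lambda_0(\xi)=\lambda(0,\xi)$. We call a unit vector $\xi$ \emph{regular} if the multiplicity of $\lambda$ is constant near $(0,\xi)$, for instance if the root is simple, and if the Hessian of $\lambda_0$ at $\xi$ has rank $d-1$. In this case we denote by $\mathcal K(\xi)$ the product of the nonzero eigenvalues of the Hessian, by $\Pi(\xi)$ the orthogonal projection onto the kernel of $A(0,\xi)-\lambda_0(\xi)$, and by $\lambda'(\xi)$ the linear form $\pa_U\lambda(0,\xi)$. The \emph{null condition} in the direction $\xi$ is $\lambda'(\xi)\Pi(\xi)=0$. The solution $U_{\rm lin}$ of the linearized problem with data $U_0$ has a radiation field (see section \ref{linear})
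\begin{equation}\label{radiation}
F(q,\xi)=\lim_{t\to\infty}t^{(d-1)/2}\,U_{\rm lin}\big(t,\,t\nabla\lambda_0(\xi)+q\xi\big).
\end{equation}
Near the front one expects that $U\approx\ve t^{-(d-1)/2}V(\tau,q,\xi)$, where
\begin{equation}\label{asymp}
\pa_\tau V+\big(\lambda'(\xi)V\big)\pa_qV=0,\qquad V\big|_{\tau=0}=F,\qquad
\tau=\tau(t)=\begin{cases}\ve\log t,&d=3,\\ 2\ve\sqrt t,&d=2.\end{cases}
\end{equation}
The characteristics of \eqref{asymp} first meet at the time $\tau_*$ given by
\begin{equation}\label{taustar}
\frac1{\tau_*}=\sup_{q\in\R,\ \xi\ {\rm regular}}\gamma(q,\xi),\qquad\qquad \gamma(q,\xi)=-\lambda'(\xi)\pa_qF(q,\xi).
\end{equation}

In one space dimension, breakdown for general systems is due to Lax \cite{La} and John \cite{J1}. For scalar wave equations in several dimensions, John \cite{J3} and H\"ormander \cite{H} showed that the solution exists until the predicted time. That a shock then forms, without symmetry, was proved by Alinhac \cite{A3} under a nondegeneracy condition on the data. This condition was removed by Christodoulou \cite{C} for irrotational fluids and by Speck \cite{S1} for other scalar wave equations. Shocks from open sets of specially prepared data have been constructed for the Euler equations with vorticity \cite{LS,BSV,SV}, for a fast wave equation coupled to slower ones \cite{S2}, and for a transport equation coupled to a hyperbolic system \cite{S3}. In all these works the shock is carried by a scalar wave or transport operator, and the proofs rely on its structure.

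For general systems Alinhac \cite{A2} constructed singular solutions in the analytic category. For elasticity, breakdown is known for radial solutions \cite{J2} and for plane waves \cite{ACY}. Arguments by contradiction with averaged quantities, as in Sideris \cite{Si1} and Jin and Zhou \cite{JZ}, give breakdown for particular systems and classes of data, but do not describe the singularity. As far as we know, the prediction \eqref{taustar} has been established neither for general systems nor for elasticity without symmetry.

Let $T_\ve$ be the lifespan of the smooth solution of \eqref{cauchy}. Our main result is:

\begin{theorem}\label{main}
Suppose that for some regular $\xi$ the function
\begin{equation}\label{Lambda}
q\longmapsto\Lambda(q,\xi)=\lambda'(\xi)\Pi(\xi)\int_{x\cdot\xi=q}U_0\,dS
\end{equation}
does not vanish identically. Then $\tau_*<\infty$ and
\begin{equation}
\limsup_{\ve\to0}\tau(T_\ve)\le\tau_*.
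\end{equation}
If $d=3$ then $\gamma=\pa_q^2\Lambda/(2\pi\sqrt{\mathcal K})$.
\end{theorem}

If the null condition fails in one regular direction, the hypothesis holds for all $U_0$ outside a proper closed linear subspace. The next theorem shows that the singularity at the front is a shock and that its time is the predicted one. Near a regular direction, which we take to be $e_d$, the front is a graph $x_d=t\sigma(y)$, where $y=x'/t$ lies in a small closed ball $B\subset\R^{d-1}$. With $q=x_d-t\sigma(y)$, the solution vanishes for $q\ge R$, for some $R$. A \emph{cap} is a set $\{y\in B,\ q\ge\phi(y)\}$, where $\phi$ is smooth and equal to a constant $\ge R+1$ near $\pa B$. Let $1/\tau_\phi$ be the maximum of $\gamma$ over the cap; see \eqref{tauphi}.

\begin{theorem}\label{shock}
Suppose that $\tau_\phi<\infty$. Let $j_0$ be an integer and let $\delta>0$ be small. There are $t_1$ and $C$ such that, for all sufficiently small $\ve$, the solution of \eqref{cauchy} exists for $0\le t\le t_1$ and continues smoothly to a region
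$$
\Omega=\{t_1\le t<T^*,\ y\in B,\ q\ge\Phi(\log t,0,y)\}.
$$
The surfaces $q=\Phi(\log t,\rho,y)$, $\rho$ constant, are characteristic, and $|\Phi(\log t_1,0,y)-\phi(y)|\le\delta$. Moreover:
\begin{enumerate}
\item[(i)] $|\tau(T^*)/\tau_\phi-1|\le\delta$.
\item[(ii)] $|U|\le C\ve t^{-(d-1)/2}$ in $\Omega$, and for $t$ close to $T^*$
$$C^{-1}\le(T^*-t)\sup_{x:\,(t,x)\in\Omega}|\nabla U(t,x)|\le C.$$
\item[(iii)] As functions of $(t,\rho,y)$, both $U$ and $\Phi$ are $C^{j_0}$ up to $t=T^*$, and $\min\pa_\rho\Phi\to0$ as $t\to T^*$.
\end{enumerate}
If instead $d=3$ and the null condition holds in all directions corresponding to $y\in B$, then the solution exists in such a region with $T^*=\infty$, and $|U|\le C\ve/t$ there.
\end{theorem}

As an application, consider a homogeneous isotropic hyperelastic material in $\R^3$, with displacement $\psi$, stored energy $\mathcal W(\nabla\psi)$ and wave speeds $c_1>c_2>0$. The number $\chi=\mathcal W'''(0)[\xi\otimes\xi,\xi\otimes\xi,\xi\otimes\xi]$ does not depend on the unit vector $\xi$. Agemi \cite{Ag} and Sideris \cite{Si2} proved that small solutions are global if $\chi=0$, and John \cite{J4} proved that $T_\ve\ge e^{c/\ve}$ in general. Write $\mathcal Rf(q,\xi)=\int_{x\cdot\xi=q}f\,dS$.

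\begin{cor}\label{elastic}
Suppose that $\chi\ne0$ and that $\psi_0,\psi_1\in C_0^\infty$ are not both divergence free. Then the elastic wave with data $\ve\psi_0$, $\ve\psi_1$ breaks down for all small $\ve$, and $\limsup_{\ve\to0}\ve\log T_\ve\le\tau_*<\infty$, where
\begin{equation}\label{elastictau}
\frac1{\tau_*}=\max_{q,\xi}\ \frac{\chi}{8\pi c_1^3}\Big(c_1\pa_q^2\mathcal R\div\psi_0-\pa_q\mathcal R\div\psi_1\Big).
\end{equation}
\end{cor}

Our results concern the fastest family only. Slower waves may break earlier, without affecting $\Omega$, so we claim no lower bound for $T_\ve$ itself. We also do not treat lower order terms in \eqref{cauchy}.

We now describe the proof. As in \cite{L}, weak energy bounds for many derivatives are combined with sharp bounds for a few derivatives, obtained by integrating along characteristics. In section \ref{frame} we split a rescaling of $U$ into the part $a$ carried by the fastest waves and the remainder $b$. In the time $s=\log t$ the system then differs by terms of size $h=t^{-1/2}$ from
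$$
\pa_sa+\nu(\kappa\cdot a)\pa_qa=0,\qquad \pa_qb=0,\qquad\qquad\nu=d\tau/ds.
$$
In section \ref{eikonal} we pass to {\bf characteristic coordinates} $q=\Phi(s,\rho,y)$, as in \cite{A2,C}. The shock forms when $\mu=\pa_\rho\Phi$ reaches $0$.

The main difficulty is that the new coefficients contain first derivatives of $\Phi$, while the eikonal equation only makes $\Phi$ as regular as $U$. For a scalar wave operator the missing derivative is recovered in \cite{C} from the Raychaudhuri equation, which is not available here. We remove it instead by using Alinhac's {\bf good unknown} \cite{A1}, at the price of a factor $1/\mu$. In section \ref{energy} we show that the {\bf energy} of $k$ derivatives is then bounded by $(\min\mu)^{-K}$, with $K$ \emph{independent of $k$}. The reason is that every top order term whose coefficient depends on $k$ has a factor $h$. Since the surfaces are characteristic for the largest root, the weight $e^\rho$, a form of the ghost weight of \cite{A4}, controls $b$ with no factor $\mu$.

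In section \ref{sharp} we interpolate, with $k$ much larger than $K$, and find that the terms we have neglected are $O(h(\min\mu)^{-1/2})$. This is integrable up to the shock and gives the {\bf sharp estimates}. Singular top order energies appear in \cite{C}, and interpolation against a rate that does not depend on the number of derivatives was used in \cite{RS} for big bang singularities. The {\bf continuity argument} is in section \ref{continuity}.

\section{Expressing the system in coordinates adapted to the front}\label{frame}
We use the standard local theory for symmetric hyperbolic systems \cite[Ch.~2]{M}. Data in $C_0^\infty$ with values near $0$ give a unique smooth solution with compact support in $x$. Its time of existence is bounded below in terms of the $H^3$ norm of the data, and on this interval each higher Sobolev norm is bounded in terms of its initial value. In particular, for \eqref{cauchy}, $U/\ve\to U_{\rm lin}$ in $C^\infty$ on bounded time intervals as $\ve\to0$.

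Fix a regular direction and rotate it to $e_d$. Write $x=(x',x_d)$, and sum Greek indices from $1$ to $d-1$. Let $\ell(\eta)=\lambda_0(\eta,1)$. The function $\lambda_0$ is convex, so $\ell''(0)$ is positive definite. Hence $\eta\mapsto y=\ell'(\eta)$ has a smooth inverse $\eta(y)$ near a closed ball $B$ with center $y_0=\ell'(0)$. We take $B$ so small that the directions of all the vectors $\xi(y)=(\eta(y),1)$, $y\in B$, are regular. With $\sigma(y)=\ell(\eta(y))-y\cdot\eta(y)$ we have
$$
\sigma'=-\eta,\qquad\sigma''=-(\ell'')^{-1},\qquad\nabla\lambda_0(\xi(y))=(y,\sigma(y)).
$$
Our coordinates are
\begin{equation}
s=\log t,\qquad y=x'/t,\qquad q=x_d-t\sigma(y).
\end{equation}
Since $\sigma$ is concave,
\begin{equation}\label{concave}
x\cdot\xi(z)-t\lambda_0(\xi(z))\le q\qquad\text{for }y,z\in B,\text{ with equality if }z=y.
\end{equation}

A smooth solution satisfies $\pa_tU+\sum A^j(0)\pa_jU=O(|U|)$ on compact time intervals. By the energy inequality in a half space, if it vanishes for $x\cdot\xi-t\lambda_0(\xi)\ge c$ at some time, then it does so at all later times. Choose $R$ such that $x\cdot\xi(y)\le R$ for $x\in\operatorname{supp}U_0$ and $y\in B$. Then
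\begin{equation}\label{support}
U=0\qquad\text{for }q\ge R,\ y\in B.
\end{equation}
By \eqref{concave}, the same holds for a solution whose data at some positive time are supported in $\{y\in B,\ q\le R\}$.

Let $P(y)=(P_1,P_2)$ be a smooth orthogonal matrix such that the columns of $P_1$ span the kernel of $A(0,\xi(y))-\ell$, where $\ell=\ell(\eta(y))$. Then
$$N(y)=-P_2^T\big(A(0,\xi(y))-\ell\big)P_2$$
is positive definite. We write matrices in the corresponding block form. Put
\begin{equation}
h=t^{-1/2},\qquad\nu=\ve t^{(3-d)/2}=\frac{d\tau}{ds},\qquad D=\diag(1,h),
\end{equation}
and define $w=(a,b)$ and $\kappa(y)$ by
\begin{equation}\label{wdef}
U=\ve t^{-(d-1)/2}PDw=\nu h^2\,(P_1a+hP_2b),\qquad\qquad\kappa\cdot a=\pa_U\lambda(0,\xi(y))P_1a.
\end{equation}
We denote by $[h]$ any expression of the form $h$ times a smooth function of $(h,\nu,y,w)$. Such a function is defined, down to $h=0$, for $(\nu,w)$ in any given bounded set, provided that $h$ is small.

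\begin{lemma}\label{form}
The system \eqref{cauchy} is equivalent to
\begin{equation}\label{euler}
S^0\pa_sw+S^\alpha\pa_\alpha w+S^q\pa_qw+Sw=0,
\end{equation}
where $S^0,S^\alpha,S^q$ are symmetric, $S^0\ge D^2/2$ for small $U$, and
\begin{equation}\label{Sform}
S^0=\diag(1,0)+[h],\quad S^\alpha=[h],\quad S^q=\diag(\nu\kappa\cdot a,-N)+[h],\quad S=[h].
\end{equation}
The linearized system is obtained by setting $\nu=0$ in the coefficients.
\end{lemma}
\begin{proof}
In the new coordinates \eqref{cauchy} reads
$$
A^0\pa_sU+(A^\alpha-y^\alpha A^0)\pa_\alpha U+t\big(A(U,\xi(y))-\ell A^0\big)\pa_qU=0.
$$
Insert \eqref{wdef} and multiply by $(\nu h^2)^{-1}DP^T$. This gives \eqref{euler} with
\begin{gather}
S^0=DP^TA^0PD,\qquad S^\alpha=DP^T(A^\alpha-y^\alpha A^0)PD,\notag\\
S^q=h^{-2}DP^T\big(A(U,\xi(y))-\ell A^0\big)PD,\label{Sdef}\\
S=-S^0\Big(\frac{d-1}2+\diag\big(0,\tfrac12\big)\Big)+DP^T(A^\alpha-y^\alpha A^0)(\pa_\alpha P)D.\notag
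\end{gather}
The multiplicity of $\lambda$ is constant, so its eigenspace has a smooth basis. Differentiating the eigenvalue equation in $\eta$ and in $U$ gives
\begin{equation}\label{pert}
P_1^T(A^\alpha(0)-y^\alpha)P_1=0,\qquad
P_1^T\,\pa_U(A-\ell A^0)\big|_{U=0}[V]\,P_1=\big(\pa_U\lambda(0,\xi(y))V\big)\,1.
\end{equation}
Since $U=\nu h^2P_1a+h^2[h]$, the first three formulas in \eqref{Sform} follow.

For the last one we must show that the matrix $M=P_1^T(A^\alpha(0)-y^\alpha)\pa_\alpha P_1$ equals $(d-1)/2$. The divergence in $y$ of the first identity in \eqref{pert} gives $M+M^T=d-1$. With $A=A(0,\xi(y))$, differentiation of $(A-\ell)P_1=0$ gives $(A^\alpha(0)-y^\alpha)P_1=-(A-\ell)\pa_{\eta_\alpha}P_1$. Therefore
$$M=-\frac{\pa\eta_\beta}{\pa y^\alpha}\,(\pa_{\eta_\alpha}P_1)^T(A-\ell)\,\pa_{\eta_\beta}P_1.$$
This is symmetric because $\pa\eta/\pa y=-\sigma''$ is.
\end{proof}

\section{The eikonal equation and the characteristic coordinates}\label{eikonal}
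Fix a cap $\phi$ and choose $\rho_1>0$ with $\rho_1+\min\phi\ge R+1$. Let $\cO=[0,\rho_1]\times B$. We change variables by
$$q=\Phi(s,\rho,y),\qquad(\rho,y)\in\cO,\qquad\mu=\pa_\rho\Phi>0.$$
From now on $w$ is regarded as a function of $(s,\rho,y)$. Subscripts $s,\rho,y,\alpha$ denote derivatives in these variables, and $Z$ denotes any one of these derivatives. We set $|f|_j=\sum_{|J|\le j}|Z^Jf|$, a pointwise quantity. The derivatives in \eqref{euler} become
\begin{equation}\label{chain}
\pa_s-\frac{\Phi_s}\mu\pa_\rho,\qquad\pa_\alpha-\frac{\Phi_\alpha}\mu\pa_\rho,\qquad\pa_q=\frac1\mu\pa_\rho.
\end{equation}
After multiplication by $\mu$, the system is
\begin{equation}\label{lagr}
\cL w+\mu Sw=0,\qquad\cL=\mu(S^0\pa_s+S^\alpha\pa_\alpha)+S^\rho\pa_\rho,\qquad S^\rho=S^q-\Phi_sS^0-\Phi_\alpha S^\alpha.
\end{equation}
By \eqref{Sdef},
$$
S^\rho=h^{-2}DP^T\big(A(U,\zeta)-cA^0(U)\big)PD,\qquad\zeta=(\eta-h^2\Phi_y,1),\quad c=\ell+h^2(\Phi_s-y\cdot\Phi_y).
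$$
The \emph{eikonal equation} is $c=\lambda(U,\zeta)$. Since $\ell'=y$, Taylor's formula puts it in the form
\begin{equation}\label{eik}
\Phi_s=h^{-2}\big(\lambda(U,\zeta)-\ell\big)+y\cdot\Phi_y=\nu\kappa\cdot a+hH(h,\nu,y,w,\Phi_y),
\end{equation}
with $H$ smooth.

Given a smooth solution $U$, equation \eqref{eik} is for each $\rho$ a scalar first order equation for $\Phi$, which can be solved locally by the method of characteristics. Both $H$ and $\pa H/\pa\Phi_y$ vanish where $w=0$ and $\Phi_y=0$. So if $\Phi=\rho+\phi$ near $\pa B$ initially, then by \eqref{support} the characteristics there are stationary and $\Phi=\rho+\phi$ there for all time. No boundary condition is needed.

\begin{lemma}\label{transport}
Suppose that \eqref{lagr} and \eqref{eik} hold, that $\nu,w,\Phi_y$ lie in a bounded set, and that $h$ is small. Then
\begin{equation}\label{Srho}
S^\rho\le0,\qquad S^\rho=\diag(0,-N)+hG_0(h,\nu,y,w,\Phi_y),
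\end{equation}
and
\begin{equation}\label{trans}
a_s=hG_1,\qquad\qquad b_\rho=hG_2.
\end{equation}
Here $G_0$ is smooth, and $G_1,G_2$ are smooth functions of $(h,\nu,y,w,Zw,Z\Phi)$. In particular they contain no negative powers of $\mu$.
\end{lemma}
\begin{proof}
We have $S^\rho\le0$ because $\lambda$ is the largest root. The second statement in \eqref{Srho} follows from \eqref{Sform} and \eqref{eik}. The dimension of the kernel of $S^\rho$ is the multiplicity of $\lambda$, which is the number of components of $a$. The lower right block $S^\rho_{22}$ is invertible. Hence the kernel is spanned by the columns of the matrix $e$ with upper block $1$ and lower block $-(S^\rho_{22})^{-1}S^\rho_{21}$, and the latter is $h$ times a smooth function. Multiplying \eqref{lagr} by $e^T/\mu$ gives
$$e^T(S^0w_s+S^\alpha w_\alpha+Sw)=0,$$
which by \eqref{Sform} is the first equation in \eqref{trans}. The second is the lower block of \eqref{lagr}, multiplied by $N^{-1}$.
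\end{proof}

\section{Weighted energy estimates on a curved background}\label{weighted}
From now on $\int$ and $\|\cdot\|$ denote the integral and the $L^2$ norm over $\cO$, at fixed $s$, with respect to the measure $e^\rho\,d\rho\,dy$.

\begin{lemma}\label{energylemma}
Suppose that $S^\rho\le0$ and that
\begin{equation}\label{coef}
|S^\rho+\diag(0,N)|+|\pa_s(\mu S^0)-\diag(\mu_s,0)|+|\pa_\alpha(\mu S^\alpha)|+|\pa_\rho S^\rho|\le C_0h.
\end{equation}
If $W=(W_a,W_b)$ vanishes for $\rho=\rho_1$ and for $y\in\pa B$, then
\begin{equation}
\frac d{ds}\int\mu\,S^0W\cdot W+c_0\|W_b\|^2\le\int\big(2W\cdot\cL W+\mu_s|W_a|^2+C_0h|W|^2\big),
\end{equation}
where $c_0>0$ is a lower bound for $N$.
\end{lemma}
\begin{proof}
By the symmetry of the coefficients,
\begin{multline*}
2e^\rho\,W\cdot\cL W=\pa_s(e^\rho\mu S^0W\cdot W)+\pa_\alpha(e^\rho\mu S^\alpha W\cdot W)+\pa_\rho(e^\rho S^\rho W\cdot W)\\
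-e^\rho S^\rho W\cdot W-e^\rho\big(\pa_s(\mu S^0)+\pa_\alpha(\mu S^\alpha)+\pa_\rho S^\rho\big)W\cdot W.
\end{multline*}
Integrate over $\cO$ with respect to $d\rho\,dy$. The only boundary term is the integral of $-S^\rho W\cdot W\ge0$ over $\rho=0$. Now use \eqref{coef}.
\end{proof}

We will also use that, for $f$ vanishing at $\rho=\rho_1$,
\begin{equation}\label{poincare}
\|f\|\le C\|f_\rho\|,\qquad\qquad\sup_\cO|f|\le\rho_1\sup_\cO|f_\rho|.
\end{equation}

\section{The radiation field of the linear problem}\label{linear}
\begin{prop}\label{linprop}
Let $w=t^{(d-1)/2}D^{-1}P^TU_{\rm lin}$. There is a smooth function $f(q,y)$ such that $w-(f,0)$ and all its derivatives with respect to $(s,q,y)$ are $O(h)$, uniformly for $(q,y)$ in compact subsets of $\R\times\operatorname{int}B$.
\end{prop}
\begin{proof}
Choose a cap containing the compact set, and take $\Phi=\rho+\phi(y)-h$ in \eqref{lagr}, with $\nu=0$. This $\Phi$ does not solve \eqref{eik}. However $\mu=1$ and $\Phi_s=h/2$. By \eqref{Sdef} and \eqref{pert} the diagonal blocks of $S^\rho$ are $-h/2$ and $-N+O(h^2)$, and the off-diagonal blocks are $O(h)$. So $S^\rho\le0$ for large $s$, and \eqref{coef} holds. By \eqref{support}, $w$ vanishes near $\rho=\rho_1$ and near $\pa B$.

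The system says that $a_s$ and $b_\rho$ are $h$ times linear combinations of $w$ and $Zw$, whose coefficients are bounded with all derivatives. Therefore
\begin{equation}\label{lintrans}
|a_s|_{k-1}+|b_\rho|_{k-1}\le Ch|w|_k.
\end{equation}
For $|I|\le k$ it follows that $|\cL Z^Iw|\le Ch|w|_k$. Indeed, the only terms in the commutator without a factor $h$ are $Z^JN\,Z^{I-J}b_\rho$ with $J\ne0$, and these are covered by \eqref{lintrans}.

Let $E=\sum_{|I|\le k}\int S^0Z^Iw\cdot Z^Iw$. Lemma \ref{energylemma} gives
$$E'+c_0\sum_{|I|\le k}\|Z^Ib\|^2\le Ch\sum_{|I|\le k}\|Z^Iw\|^2,$$
so $E'\le ChE$ for large $s$, and $E$ is bounded. Thus $|a|_k+h|b|_k$ is bounded in $L^2$. By \eqref{lintrans} and \eqref{poincare}, $|b|_{k-1}$ is bounded in $L^2$. Using them once more, $|a_s|_{k-2}+|b|_{k-2}=O(h)$ in $L^2$. Since $k$ is arbitrary and $\int_s^\infty h\,ds=2h$, the proposition follows from Sobolev's lemma.
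\end{proof}

Let $\xi=\xi(y)/|\xi(y)|$. The point $t\nabla\lambda_0(\xi)+r\xi$ has coordinates $(q,y)=(|\xi(y)|r,y)+O(1/t)$. So the limit \eqref{radiation} exists, and $F(r,\xi)=P_1f(|\xi(y)|r,y)$. Since $\lambda$ is homogeneous of degree one in $\xi$, we get $\gamma(r,\xi)=-\kappa\cdot\pa_qf(|\xi(y)|r,y)$. The number $\tau_\phi$ in Theorem \ref{shock} is thus given by
\begin{equation}\label{tauphi}
\frac1{\tau_\phi}=\max_{y\in B,\ q\ge\phi(y)}\big(-\kappa(y)\cdot\pa_qf(q,y)\big).
\end{equation}

\begin{lemma}\label{radon}
For every regular $\xi$,
\begin{equation}\label{abel}
\pa_q\Lambda(q,\xi)=-\sqrt{\mathcal K(\xi)}\int_{\R^{d-1}}\gamma\big(q+|z|^2/2,\xi\big)\,dz.
\end{equation}
If $\Lambda(\cdot,\xi)\not\equiv0$ then $\gamma(q,\xi)>0$ for some $q$. If $d=3$ then $\pa_q^2\Lambda=2\pi\sqrt{\mathcal K}\,\gamma$.
\end{lemma}
\begin{proof}
We may assume that $\xi=e_d$. The integral of $\Pi(\xi)U_{\rm lin}$ over the plane $x_d=t\lambda_0(\xi)+q$ does not depend on $t$. On this plane, the support property for the vectors $(\eta,1)$ with $|\eta|=t^{-1/2}$ shows that $U_{\rm lin}=0$ unless $|x'-ty_0|\le C\sqrt t$. Substitute $x'=ty_0+\sqrt t\,z$ and let $t\to\infty$. Since $\sigma(y_0)=\lambda_0(\xi)$ and $\sigma'(y_0)=0$, Proposition \ref{linprop} gives
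$$
\Pi(\xi)\int_{x_d=q}U_0\,dS=\int_{\R^{d-1}}F\big(q+\tfrac12\ell''(0)^{-1}z\cdot z,\xi\big)\,dz.
$$
As $\mathcal K=\det\ell''(0)$, this implies \eqref{abel}. If $\gamma(\cdot,\xi)\le0$, then $\Lambda(\cdot,\xi)$ is monotone and has compact support, so it vanishes. For $d=3$ the integral in \eqref{abel} equals $2\pi\int_q^\infty\gamma\,dq$.
\end{proof}

\section{Estimates for the density of the characteristic surfaces}\label{density}
In sections \ref{density}--\ref{sharp} we assume that $\tau_\phi<\infty$. In characteristic coordinates the solution of the asymptotic equation is
\begin{equation}
\bar w=(\bar a,0),\qquad\bar a(\rho,y)=f(\rho+\phi(y),y),\qquad\bar\Phi=\rho+\phi+\tau\,\kappa\cdot\bar a.
\end{equation}
By \eqref{tauphi}, $\min_\cO\bar\Phi_\rho=1-\tau/\tau_\phi$.

Let $k$ be a large integer and put $j=[k/2]+2$. Constants denoted by $K$ depend only on $\tau_\phi$, $\sup|\kappa|$ and $\sup|\bar a_\rho|$. Constants denoted by $C$, and those in $O(\cdot)$, may also depend on $k$, the system, $U_0$ and the cap. Neither kind depends on the three parameters $\delta,s_1,\ve$, which are chosen in this order: $\delta\le1/4$ is small in terms of the constants $K$, then the time $s_1=\log t_1$ is large, and finally $\ve$ is small. We put $h_1=t_1^{-1/2}$.

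On the interval $[s_1-1,s_1]$ let $U$ be the solution of \eqref{cauchy}, and let $\Phi$ solve \eqref{eik} with $\Phi=\rho+\phi$ at $s=s_1-1$. As $\ve\to0$ we have $\tau,\nu\to0$ on this interval, and $w$ converges in $C^\infty$ to its linear counterpart. The limiting eikonal equation is $\Phi_s=hH$, with $H$ independent of $w$. Hence, by Proposition \ref{linprop},
\begin{equation}\label{initial}
|w-\bar w|_k+|\Phi-\bar\Phi|_k\le Ch_1\qquad\text{on }[s_1-1,s_1]\times\cO.
\end{equation}

By a \emph{solution} on $[s_1-1,s']$ we mean a smooth continuation of this pair $(w,\Phi)$ to $[s_1-1,s']\times\cO$ which satisfies \eqref{lagr} and \eqref{eik}, with $\mu>0$, with $w=0$ where $\Phi\ge R$, and with $\Phi=\rho+\phi$ near $\pa B$. Until the end of section \ref{sharp} we consider a solution that satisfies the assumption
\begin{equation}\label{boot}
|w-\bar w|_j+|\Phi-\bar\Phi|_j\le\delta\qquad\text{on }[s_1-1,s']\times\cO.
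\end{equation}
Then
\begin{equation}\label{mumin}
\big|\min_\cO\mu-(1-\tau/\tau_\phi)\big|\le\delta.
\end{equation}
Since $\mu>0$, it follows that $\tau\le2\tau_\phi$. Hence $\nu\le K$ and $|w|_j+|\Phi|_j\le C$. Lemma \ref{transport} therefore applies, and \eqref{coef} holds with $C_0=C$. Near $\rho=\rho_1$ and near $\pa B$ we have $\Phi>R$, so $w$ vanishes there. Differentiating \eqref{eik} gives
\begin{equation}\label{mus}
\mu_s=\nu\,\kappa\cdot a_\rho+O(h).
\end{equation}
Define $\mu_*(s)=\min\big(1/2,\min_\cO\mu\big)$.

\begin{lemma}\label{mulemma}
The function $\mu_*$ is nonincreasing. Where $\mu_*<1/2$ we have $h\le h_1\nu$ and
\begin{equation}\label{murate}
-K\nu\le\mu_*'\le-\nu/K\qquad\text{almost everywhere.}
\end{equation}
At a point where $\mu\le1/2$ we have $|a_\rho|\ge1/K$. Moreover
\begin{equation}\label{muint}
\int_{s_1}^s\frac{\nu}{\mu_*}\,ds\le K\log\frac1{\mu_*(s)},\qquad\qquad\int_{s_1}^s\frac h{\sqrt{\mu_*}}\,ds\le Kh_1.
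\end{equation}
\end{lemma}
\begin{proof}
At a point where $\mu\le1/2$, \eqref{boot} gives $\tau\,\kappa\cdot\bar a_\rho\le-1/4$. So $\tau\ge\tau_\phi/4$ and $\kappa\cdot\bar a_\rho\le-1/(8\tau_\phi)$ there. For small $\delta$ it follows that $\kappa\cdot a_\rho\le-1/(10\tau_\phi)$.

In the range $\tau\ge\tau_\phi/4$ the ratio $h/\nu$ tends to $0$ uniformly as $\ve\to0$. Indeed it equals $\ve^{-1}e^{-\tau/(2\ve)}$ if $d=3$, and $4\ve/\tau^2$ if $d=2$. So $h\le h_1\nu$ there, and \eqref{mus} gives $-K\nu\le\mu_s\le-\nu/K$ at the point.

The function $\mu_*$ is Lipschitz. Where it is differentiable and less than $1/2$, its derivative equals $\mu_s$ at a minimum point. This proves \eqref{murate} and the monotonicity.

On the interval where $\mu_*=1/2$, the integrals in \eqref{muint} are at most $4\tau_\phi$ and $3h_1$. On the remaining interval use $\nu\le-K\mu_*'$ and $h\le h_1\nu$.
\end{proof}

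\section{Energy estimates for the nonlinear problem}\label{energy}
\begin{prop}\label{highorder}
Under the assumption \eqref{boot} we have, for $s_1\le s\le s'$,
\begin{equation}\label{high}
\sum_{|J|\le k-1}\big(\|Z^Jw\|+\|Z^J\Phi\|\big)\le C\mu_*^{-K}.
\end{equation}
\end{prop}

We stress that $K$ does not depend on $k$. Put
$$X=1+|w|_k+|\Phi|_k,\qquad\qquad Y=|a|_{k-1}.$$
Fix $I$ with $|I|=k$, and write $\dot w=(\dot a,\dot b)=Z^Iw$ and $\dot\Phi=Z^I\Phi$. Let $G$ be a smooth function of $(h,\nu,y,w,Zw,Z\Phi)$. We have $Zh=O(h)$ and $Z\nu=O(\nu)$. Since $2j>k$, each term that the chain rule produces from at most $k$ derivatives of $G$ has at most one factor with more than $j$ derivatives of $w$ or $\Phi$. Therefore
\begin{gather}
|hG|_{j-1}\le Ch,\qquad\qquad|hG|_{k-1}\le ChX,\label{tame1}\\
Z^I(hG)=h\,\frac{\pa G}{\pa(Zw)}Z\dot w+h\,\frac{\pa G}{\pa(Z\Phi)}Z\dot\Phi+O(hX).\label{tame2}
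\end{gather}

\subsection{The equations for the good unknown}
Define
\begin{equation}
\Psi=\frac{\dot\Phi}\mu,\qquad\qquad W=(W_a,W_b)=\dot w-\Psi w_\rho.
\end{equation}

\begin{lemma}\label{good}
We have
\begin{gather}
\cL W=\big(-\nu(\kappa\cdot W_a)\,a_\rho+O(\nu Y),\ 0\big)+O\big(h(X+|\Psi|)\big),\label{Weq}\\
\dot\Phi_s-h\frac{\pa H}{\pa\Phi_\alpha}\dot\Phi_\alpha=\nu\,\kappa\cdot(W_a+\Psi a_\rho)+O(\nu Y)+O(hX).\label{Phieq}
\end{gather}
\end{lemma}
\begin{proof}
We have $Z^I(\nu\kappa\cdot a)=\nu\kappa\cdot\dot a+O(\nu Y)$ and $\dot a=W_a+\Psi a_\rho$. So \eqref{Phieq} follows from \eqref{eik} and \eqref{tame2}.

To prove \eqref{Weq}, regard the left side of \eqref{lagr} as a function of $w$, $Zw$ and $Z\Phi$, without substituting the eikonal equation. By \eqref{Sform} it equals
\begin{equation}\label{split}
\big(\mu a_s+(\nu\kappa\cdot a-\Phi_s)a_\rho,\ -Nb_\rho\big)+hG.
\end{equation}
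Apply $Z^I$. By \eqref{lagr}, the sum of all terms containing $k+1$ derivatives of $w$ or $\Phi$, together with the term $(\nu\kappa\cdot a-\Phi_s)\dot a_\rho$ as it occurs in $\cL\dot w$, is
\begin{equation}\label{top}
\mathcal T=\cL\dot w+\dot\Phi_\rho\,(S^0w_s+S^\alpha w_\alpha+Sw)-(\dot\Phi_sS^0+\dot\Phi_\alpha S^\alpha)w_\rho.
\end{equation}
The remaining terms from $hG$ are $O(hX)$ by \eqref{tame2}. The remaining terms from the first part of \eqref{split} are $\big(Z^I(\nu\kappa\cdot a)\,a_\rho,0\big)$ and multiples of
$$
Z^J\mu\;Z^{I-J}a_s,\qquad Z^J(\nu\kappa\cdot a-\Phi_s)\,Z^{I-J}a_\rho\qquad(0<|J|<k),
$$
and of $Z^JN\,Z^{I-J}b_\rho$ with $J\neq0$. In these we substitute
$$a_s=hG_1,\qquad\nu\kappa\cdot a-\Phi_s=-hH,\qquad b_\rho=hG_2.$$
The substituted expression is differentiated at most $k-1$ times. In the first two products, one of the two factors involves at most $j$ derivatives of $w$ and $\Phi$. By \eqref{tame1} all three products are $O(hX)$. Hence
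\begin{equation}\label{T1}
\mathcal T=\big(-\nu(\kappa\cdot\dot a)\,a_\rho+O(\nu Y),\ 0\big)+O(hX).
\end{equation}

Next let $w_q=w_\rho/\mu$, so that $\dot w=W+\dot\Phi\,w_q$. Then
$$
\cL(\dot\Phi\,w_q)=\dot\Phi\,\cL w_q+(\dot\Phi_sS^0+\dot\Phi_\alpha S^\alpha)w_\rho+\dot\Phi_\rho\,S^\rho w_\rho/\mu.
$$
By \eqref{lagr}, $S^\rho w_\rho/\mu=-(S^0w_s+S^\alpha w_\alpha+Sw)$. So all the derivatives of $\dot\Phi$ in \eqref{top} cancel, and
\begin{equation}\label{T2}
\mathcal T=\cL W+\dot\Phi\,\cL w_q.
\end{equation}

Finally, $\cL/\mu$ is the principal part of \eqref{euler}, and we differentiate that equation with respect to $q$. By \eqref{chain} the first derivatives of $w$ with respect to $(s,q,y)$ are $O(1/\mu)$. By \eqref{Sform} the only $q$ derivative of a coefficient that has no factor $h$ is $\nu\kappa\cdot a_\rho/\mu$. As $\mu\le C$, this gives
$$
\mu^{-1}\cL w_q=\big(-\nu(\kappa\cdot a_\rho)\,a_\rho\,\mu^{-2},\ 0\big)+O(h\mu^{-2}).
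$$
Thus $\dot\Phi\,\cL w_q=\big(-\nu(\kappa\cdot a_\rho)\Psi a_\rho,0\big)+O(h|\Psi|)$. Together with \eqref{T1} and \eqref{T2} this proves \eqref{Weq}.
\end{proof}

\subsection{Proof of \eqref{high}}
We now indicate the dependence on $I$. Let
$$
E_I=\int\mu\,\big(S^0W^I\cdot W^I+|\Psi^I|^2\big),\qquad
E=1+\sum_{|I|=k}E_I+\sum_{|J|<k}\big(\|Z^Ja\|^2+\|Z^J\Phi\|^2\big).
$$
Since $S^0\ge D^2/2$,
\begin{equation}\label{coercive}
\|W^I_a\|^2+h^2\|W^I_b\|^2+\|\Psi^I\|^2\le2E_I/\mu_*.
\end{equation}
By \eqref{poincare}, \eqref{trans} and \eqref{tame1},
\begin{equation}\label{blow}
\|Z^Jb\|\le Ch\|X\|,\qquad|J|<k.
\end{equation}
Also $|Z^Iw|+|Z^I\Phi|\le|W^I|+C|\Psi^I|$. For $s_1$ large the right side of \eqref{blow} can be absorbed, and we obtain
\begin{equation}\label{Xbound}
Q:=\|X\|^2+\sum_{|I|=k}\big(\|W^I\|^2+\|\Psi^I\|^2\big)\le C\frac E{\mu_*}+C\sum_{|I|=k}\|W^I_b\|^2.
\end{equation}

Apply Lemma \ref{energylemma} to $W^I$, using \eqref{Weq} and \eqref{mus}. Multiply \eqref{Phieq} by $2\Psi=2\dot\Phi/\mu$. With $v^\alpha=h\,\pa H/\pa\Phi_\alpha$, its left side becomes
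$$
\pa_s(\mu\Psi^2)-\pa_\alpha(v^\alpha\mu\Psi^2)+\big(\mu_s+\mu\,\pa_\alpha v^\alpha-v^\alpha\mu_\alpha\big)\Psi^2.
$$
The last coefficient is $\nu\kappa\cdot a_\rho+O(h)$. The second term integrates to zero, because $\dot\Phi=0$ near $\pa B$. For the terms involving $Y$ we use
$$C\nu Y(|W_a|+|\Psi|)\le\nu(|W_a|^2+\Psi^2)+C\nu Y^2.$$
Since $|\kappa|+|a_\rho|\le K$, the result is
\begin{equation}\label{EI}
E_I'+c_0\|W_b^I\|^2\le K\nu\big(\|W^I_a\|^2+\|\Psi^I\|^2\big)+C\nu E+ChQ.
\end{equation}
The first term on the right involves only the same multiindex $I$, so the number of multiindices does not enter $K$ when we sum. For $|J|<k$, \eqref{trans}, \eqref{eik} and \eqref{tame1} give
$$\frac d{ds}\big(\|Z^Ja\|^2+\|Z^J\Phi\|^2\big)\le C\nu E+ChQ.$$
Add these inequalities and use \eqref{coercive} and \eqref{Xbound}. For $s_1$ large the terms $Ch\|W_b^I\|^2$ are absorbed on the left. By Lemma \ref{mulemma} we also have $Ch/\mu_*\le2Ch+\nu/\mu_*$. Hence
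\begin{equation}\label{gronwall}
E'\le\Big(\frac{K\nu}{\mu_*}+C\nu+Ch\Big)E.
\end{equation}
By \eqref{initial}, $E(s_1)\le C$. Since $\int\nu\,ds\le2\tau_\phi$, it follows from \eqref{muint} that $E\le C\mu_*^{-K}$.

This proves \eqref{high} for $a$ and $\Phi$. By \eqref{Xbound} and \eqref{coercive} we have $h^2\|X\|^2\le CE/\mu_*$, so \eqref{blow} proves it for $b$. \qed

\section{The sharp estimates for low derivatives}\label{sharp}
\begin{prop}\label{improve}
If $k$ is sufficiently large, then under the assumption \eqref{boot} we have, for $s_1\le s\le s'$,
\begin{equation}\label{ws}
|w_s|_j+|\Phi_s-\nu\kappa\cdot a|_j\le Ch\,\mu_*^{-1/2}
\end{equation}
and
\begin{equation}\label{improved}
|w-\bar w|_j+|\Phi-\bar\Phi|_j\le Ch_1.
\end{equation}
\end{prop}
\begin{proof}
The dimension of $\cO$ is at most $3$. So \eqref{high}, Sobolev's lemma, \eqref{initial} and the monotonicity of $\mu_*$ give
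$$|w|_{k-3}+|\Phi|_{k-3}\le C\mu_*(s)^{-K}\qquad\text{on }[s-1,s]\times\cO.$$
On this convex set we have the interpolation inequality
$$\|g\|_{C^{j+2}}\le C\|g\|_{C^j}^{1-\theta}\|g\|_{C^{k-3}}^\theta,\qquad\theta=\frac2{k-3-j}.$$
Because $K$ does not depend on $k$, we can choose $k$ so large that $K\theta\le1/2$. With \eqref{boot} this gives
$$|w|_{j+2}+|\Phi|_{j+2}\le C\mu_*^{-1/2}.$$
By the chain rule, as before,
$$|hG_1|_{j+1}+|hG_2|_{j+1}+|hH|_{j+1}\le Ch\mu_*^{-1/2}.$$
This bounds $a_s$ and $\Phi_s-\nu\kappa\cdot a$, by \eqref{trans} and \eqref{eik}. Integrating $b_\rho=hG_2$ from $\rho=\rho_1$ gives $|b|_{j+1}\le Ch\mu_*^{-1/2}$, which includes the bound for $b_s$. This proves \eqref{ws}.

Now $\bar w$ is independent of $s$. Integrating \eqref{ws} in $s$ and using \eqref{muint} and \eqref{initial} gives $|w-\bar w|_j\le Ch_1$. Finally
$$\pa_s(\Phi-\bar\Phi)=\nu\kappa\cdot(a-\bar a)+hH,$$
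and a second integration, using $\int\nu\,ds\le2\tau_\phi$, completes the proof of \eqref{improved}.
\end{proof}

\section{The continuity argument}\label{continuity}
\subsection{Uniqueness and continuation}
A solution $(w,\Phi)$ in the sense of section \ref{density} defines a smooth solution $U$ of \eqref{cauchy} in the region $y\in B$, $q\ge\Phi(s,0,y)$, when it is extended by $0$ beyond $\rho=\rho_1$. Let $\widetilde U$ be another smooth solution in this region, which satisfies \eqref{support} and agrees with $U$ at some time. Define $\widetilde w$ by \eqref{wdef} and express it in the coordinates $\Phi$ belonging to $U$. On a compact time interval we have $\cL(w-\widetilde w)=O(|w-\widetilde w|)$, and $\mu S^0$ is uniformly positive. By Lemma \ref{energylemma} and Gronwall's inequality,
\begin{equation}\label{unique}
\widetilde U=U\quad\text{in the region at all later times.}
\end{equation}

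Suppose now that we have a solution on $[s_1-1,s^*)$, $s^*<\infty$, which satisfies \eqref{boot} and has $\inf\mu>0$. We claim that it continues past $s^*$. By \eqref{chain}, the $C^j$ norm of $w$ as a function of $(q,y)$ is bounded. At a time $s'<s^*$, extend $w$ across the graph $q=\Phi(s',0,y)$ by Seeley's reflection \cite{Se} in the variable $q$, with a cutoff. The extension is smooth, its $C^0$ and $C^j$ norms are bounded independently of $s'$, and it has compact support in $\{y\in\operatorname{int}B,\ q\le R\}$.

Solve \eqref{cauchy} in all of $\R^d$ with these data, and then solve \eqref{eik} by characteristics. Both steps are possible, with $\mu>0$, on a time interval whose length does not depend on $s'$. The new solution satisfies \eqref{support}. By \eqref{unique} and uniqueness for \eqref{eik}, it agrees with the old one for $s<s^*$. Taking $s'$ close to $s^*$ proves the claim.

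\subsection{Proof of Theorem \ref{shock}}
Fix $k$ as in Proposition \ref{improve}, and so large that $j\ge j_0$. Choose $s_1$ so large that the right sides of \eqref{initial} and \eqref{improved} are at most $\delta/2$. Let $s^*$ be the supremum of those $s'$ for which there is a solution on $[s_1-1,s']$ satisfying \eqref{boot}, and put $T^*=e^{s^*}$. Since $\tau\le2\tau_\phi$, we have $s^*<\infty$.

If $\mu_*$ had a positive limit at $s^*$, the solution would continue past $s^*$. By \eqref{improved} it would still satisfy \eqref{boot} on a longer interval, contrary to the definition of $s^*$. Hence $\mu_*\to0$ as $s\to s^*$, and (i) follows from \eqref{mumin}.

The bound for $U$ in (ii) follows from \eqref{wdef} and \eqref{boot}. By \eqref{chain}, $|\nabla U|\le C\ve t^{-(d-1)/2}/\mu_*$. Once $\mu_*<1/2$, the reverse inequality holds with another constant at a point where $\mu=\mu_*$, because $|a_\rho|\ge1/K$ there. By \eqref{murate}, $\mu_*$ is then comparable to $\tau(T^*)-\tau(t)$. Since $d\tau/dt=\ve t^{-(d-1)/2}$, this proves (ii). By \eqref{ws} and \eqref{muint}, the $s$ derivatives of $Z^Jw$ and $Z^J\Phi$, $|J|\le j$, are integrable up to $s^*$, uniformly on $\cO$. This proves (iii).

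Finally suppose that $d=3$ and $\kappa=0$ on $B$. Then $\nu=\ve$ is bounded for all time and $\bar\Phi=\rho+\phi$, so \eqref{boot} gives $\mu_*=1/2$ and the same bounds for $w$ and $\Phi$ as before. In sections \ref{energy} and \ref{sharp}, every term with an explicit factor $\nu$ arises from $\nu\kappa\cdot a$ and is now absent. In particular \eqref{gronwall} becomes $E'\le ChE$. So \eqref{improved} holds with no restriction on $\tau$, and the argument above gives $s^*=\infty$. \qed

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{radon}, $\tau_*<\infty$ and the formula for $\gamma$ holds. Let $\xi$ be regular with $\gamma(q_0,\xi)>0$. Rotate $\xi$ to $e_d$ and choose a cap with $\phi(y_0)\le q_0$. Then $\tau_\phi\le1/\gamma(q_0,\xi)$. If $T_\ve>T^*$, the solution of \eqref{cauchy} would agree in $\Omega$ with that of Theorem \ref{shock}, by \eqref{support} and \eqref{unique}. This contradicts (ii). Hence
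$$\tau(T_\ve)\le\frac{1+\delta}{\gamma(q_0,\xi)}$$
for all small $\ve$. Let $\delta\to0$ and take the infimum over $(q_0,\xi)$. \qed

\section{Elastic and magnetohydrodynamic waves}
\subsection{Proof of Corollary \ref{elastic}}
The equations of motion are $\pa_t^2\psi^i=\mathcal C^{ij,kl}(\nabla\psi)\pa_j\pa_l\psi^k$, where $\mathcal C=\mathcal W''$. Adding a multiple of $\operatorname{tr}(M^2)-(\operatorname{tr}M)^2$ to $\mathcal W(M)$ changes neither the equations nor $\chi$. We may therefore assume that
$$\mathcal C(0)[M,M]=c_2^2|M|^2+(c_1^2-c_2^2)(\operatorname{tr}M)^2,$$
which is positive definite. The unknowns $v=\pa_t\psi$ and $M_{kl}=\pa_l\psi^k$ then satisfy the symmetric hyperbolic system
$$
\pa_tv^i=\mathcal C^{ij,kl}(M)\,\pa_jM_{kl},\qquad\qquad\mathcal C^{ij,kl}(M)\,\pa_tM_{kl}=\mathcal C^{ij,kl}(M)\,\pa_lv^k.
$$
Its nonzero characteristic roots are $\pm$ the square roots of the eigenvalues of the matrix $\mathcal C^{ij,kl}\xi_j\xi_l$. The largest root at $M=0$ is $\lambda_0=c_1|\xi|$, and it is simple. So every direction is regular, and $\mathcal K=c_1^2$.

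For $|\xi|=1$ the eigenvector is $r=(v,M)=(-c_1\xi,\,\xi\otimes\xi)$, and $\lambda'(\xi)r=\chi/(2c_1)$. In the scalar product $A^0(0)=\diag(1,\mathcal C(0))$, the square of the length of $r$ is $2c_1^2$. Since $\pa_q\mathcal R(\xi\cdot\psi_i)=\mathcal R\div\psi_i$, we find
$$
\Lambda=\frac{\chi}{4c_1^3}\Big(c_1^2\,\mathcal R\div\psi_0-c_1\mathcal R(\xi\cdot\psi_1)\Big),
$$
and Theorem \ref{main} gives \eqref{elastictau}. Under $(q,\xi)\mapsto(-q,-\xi)$ the first term in $\Lambda$ is even and the second is odd. So if $\Lambda\equiv0$ then both vanish, and $\div\psi_0=\div\psi_1=0$ because the Radon transform is injective. \qed

\subsection{Fast magnetosonic waves}
Consider ideal isentropic magnetohydrodynamics in $\R^3$, in its usual symmetric form, with a pressure law satisfying $p'>0$ and $p''\ge0$. Take a background at rest with density $\varrho$ and a constant magnetic field $\mathcal B\ne0$ parallel to $e_3$. With $c^2=p'(\varrho)$, $c_A^2=|\mathcal B|^2/\varrho$ and $c_f^2=c^2+c_A^2$, the largest root satisfies
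$$
2\lambda_0^2=c_f^2|\xi|^2+\big(c_f^4|\xi|^4-4c^2c_A^2\xi_3^2|\xi|^2\big)^{1/2}.
$$
It is simple near $\xi=e_1$, and there
$$\lambda_0^2=c_f^2|\xi|^2-c^2c_A^2c_f^{-2}\xi_3^2+O(\xi_3^4).$$
Since $c^2c_A^2<c_f^4$, the direction $e_1$ is regular. The eigenvector has components $(\varrho,\,c_fe_1,\,\mathcal B)$ in density, velocity and field. Along it the derivative of $\lambda$ is $c_f+(\varrho p''+c_A^2)/(2c_f)>0$, so the null condition fails. Theorem \ref{main} therefore gives $T_\ve\le e^{C/\ve}$ for all compactly supported perturbations with divergence free magnetic field, outside a proper closed linear subspace, and Theorem \ref{shock} describes the shock at the fast front.

\end{document}
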